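\documentclass[10pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheoremstyle{sc}{\medskipamount}{\medskipamount}{\itshape}{}{\scshape}{.}{ }{}
\newtheoremstyle{scr}{\medskipamount}{\medskipamount}{}{}{\scshape}{.}{ }{}
\theoremstyle{sc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{corollary}{Corollary}
\theoremstyle{scr}
\newtheorem*{defin}{Definition}
\newtheorem*{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\EE}{\mathbf{E}}
\newcommand{\modes}{\mathcal{Z}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\pot}{\varphi}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

\title{The main cluster in multidimensional Burgulence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

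\maketitle

\begin{abstract}\noindent
We find the long-time distribution of matter for the Burgers equation on a flat torus of any dimension. The force is potential, statistically homogeneous, smooth in space and white in time, and the particles go on moving after they reach the shocks. We prove that the stationary inviscid flow collects all the matter, up to an exponentially small part, in a single massive point if and only if the forced wave vectors generate the dual lattice. This extends the one-dimensional main shock theorem of E, Khanin, Mazel and Sinai to all dimensions. The particles absorbed by the point fill an open cell whose complement has dimension at least $d-1$ and less than $d$. At small viscosity $\nu$ particles approach each other at the rate $e^{-ct/\nu}$, and the limits of large time and of vanishing viscosity commute.
\end{abstract}

\section{Introduction}

This paper is about the final fate of matter in Burgers turbulence. The velocity is a potential solution of the randomly forced Burgers equation on a $d$-dimensional torus, and the matter is carried by this velocity. We refer to the survey \cite{BK} for the background.

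On the circle the fate is known. E, Khanin, Mazel and Sinai \cite{EKMS} proved that the stationary inviscid solution has one \emph{main shock}. Every other shock merges with it, so it gathers all the matter. Much of their theory has been carried over to higher dimensions. There is a unique stationary solution and a unique global minimizer \cite{IK,GIKP}. For kicked forces the minimizer is hyperbolic and the solutions converge exponentially \cite{KZ,IKZ}. The geometric analogue of the main shock is the \emph{topological shock} \cite{BIK}, a network of codimension one which winds around the torus.

These works study minimizers of the action, and a minimizer describes a particle only until it meets a shock. What happens afterwards was found by Bogaevsky \cite{B}. He showed that the viscous trajectories have limits, and that the limit particles move inside the shocks. At certain nodes of the shock they form points of positive mass, called \emph{clusters}. A cluster can leave its node, travel along the shock, and merge with another cluster. This dynamics was extended to convex Hamiltonians in \cite{KS,CCHW}.

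Where does the matter end up? The shape of the shock does not tell us. For example, the unforced equation on the hexagonal torus $\R^2/\Lambda$ has the solution $\dist(x,\Lambda)^2/2t$. Its shock has two immobile nodes, and each keeps half of the matter forever. Under a random force the matter could also be stretched along the shock, and the order-preserving arguments used on the circle are not available. We know of no earlier answer for $d\ge 2$. Our main results are the following.

1) Suppose that the force has no translation symmetry. Then there is one point $z(t)$, determined by the past of the force, which absorbs any given particle of the stationary flow in a finite time with an exponential tail. We call it the \emph{main cluster}. If the force has a group $\Gamma$ of translation symmetries, the matter collects on one coset of $\Gamma$. This covers all smooth homogeneous white forces, however few harmonics they contain.

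2) The particles absorbed by the main cluster form an open set homeomorphic to $\R^d$. Its complement has dimension at least $d-1$ and less than $d$.

3) At small viscosity $\nu$ any two particles of the stationary flow approach each other at the rate $e^{-ct/\nu}$. For any initial velocity the matter concentrates at $z(t)$ as $t\to\infty$ and $\nu\to0$ in any order. In particular, the convergence of trajectories, proved in \cite{B} on finite time intervals, holds in the mean uniformly for all times.

The proof rests on a \emph{trap}. It is a node where $d+1$ branches of the solution meet and their velocities form a regular simplex, as at the cluster-forming nodes of \cite{B}. We show that the trap survives any small perturbation of the potential in the uniform norm, however many new shocks the perturbation creates. At viscosity $\nu$ it contracts all distances by $e^{-c/\nu}$. Next we show that a few harmonics suffice to build the trap and to lead two given particles into it. Here we use the saturation method of Agrachev and Sarychev \cite{AS}, in the form developed for the Schr\"odinger equation by Duca and Nersesyan \cite{DN}. Such a manoeuvre is rare, but the rest of the time the flow expands distances only at a bounded rate, so the traps win. The general scheme of combining control with local contraction is familiar from synchronization by noise \cite{FGS}.

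\section{Adhesion of particles}

Let $M=\R^d/\Lambda$ be a flat torus, and let $\Lambda^*=\{k: k\cdot\Lambda\subset2\pi\Z\}$ be the dual lattice. The velocity is $\nabla\pot$, where
\begin{equation}\label{eq}
\pot_t+\tfrac12|\nabla\pot|^2=\nu\Delta\pot+G_t ,\qquad
G(x,t)=\sum_{k\in\modes}\sigma_k\bigl(W_k(t)\cos k\cdot x+W_k'(t)\sin k\cdot x\bigr).
\end{equation}
Here $\modes\subset\Lambda^*\setminus\{0\}$ is a non-empty set of wave vectors, and $W_k$, $W_k'$ are independent standard two-sided Brownian motions. We assume that $\sigma_k>0$ and $\sum\sigma_k|k|^m<\infty$ for all $m$. The equation is understood pathwise, as an equation for $\pot-G$. We write $\F_t$ for the $\sigma$-algebra generated by the increments of $G$ before the time $t$.

Initial potentials are assumed to be \emph{semiconcave}, that is, their second derivatives are bounded above. For $\nu>0$ a particle moves by the law $\dot x=\nabla\pot(x,t)$. For $\nu=0$ the potential and the trajectories are defined as limits as $\nu\to0$, following \cite{B}. In Section~\ref{s:semi} we check that these limits exist for our rough force. We denote by $X_{s,t}(a)$ the position at time $t$ of the particle which is at $a$ at time $s$, and put $X_t=X_{0,t}$.

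\begin{defin}
The set $\modes$ is \emph{generating} if it generates the group $\Lambda^*$. It is \emph{irreducible} if it is not the union of two non-empty mutually orthogonal subsets.
\end{defin}

For example, on the standard torus the $d$ vectors $e_1,e_1+e_2,\dots,e_1+e_d$ form a generating irreducible set. The set $\{e_1,\dots,e_d\}$ is generating, but reducible for $d\ge2$.

Throughout the paper $c$, $C$ and $\nu_0$ are positive constants which depend only on the torus and on the law of the force, unless stated otherwise. Their values may change from line to line.

\begin{theorem}\label{t:pair}
Let $\modes$ be generating and irreducible. Then the following estimates hold for every initial potential, all $a,b\in M$ and all $t\ge0$.

{\bf Adhesion:} If $\nu=0$, then
$$
\PP\{X_t(a)\ne X_t(b)\}\le Ce^{-ct}.
$$

{\bf Contraction:} If $0<\nu\le\nu_0$, then
$$
\PP\{\dist(X_t(a),X_t(b))>e^{-ct/\nu}\}\le Ce^{-ct}.
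$$
\end{theorem}

Below we put $e^{-c/\nu}=0$ for $\nu=0$, so that the first estimate is a case of the second.

\begin{corollary}
In addition let $\nu=0$. Suppose that a unit mass is initially distributed by a measure $\mu$, and let $m(t)$ be the mass outside the heaviest cluster. Then $\EE\, m(t)\le Ce^{-ct}$. If $\mu$ is uniform, then almost surely
$$
e^{-Ct}\le m(t)\le e^{-ct}\quad\text{for all large }t.
$$
\end{corollary}

\begin{proof}
For a fixed $b$ we have $m(t)\le\mu\{a:X_t(a)\ne X_t(b)\}$, so the first claim follows from Fubini's theorem. Since $m$ does not increase, the Borel--Cantelli lemma gives the almost sure upper bound.

The map $X_t$ is homotopic to the identity, hence onto. By Lemma~\ref{l:traj} and the estimate (\ref{ld}) below, its Lipschitz constant is almost surely at most $e^{Ct}$ for large $t$. The particles outside one cluster cover the whole torus except one point. So their share of the initial volume is at least $e^{-Cdt}$.
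\end{proof}

\begin{remark}
The proof of Theorem~\ref{t:pair} does not use homogeneity. It applies without change to a finite sum $G=\sum F_j(x)W_j(t)$ with smooth $F_j$, if the span of the $F_j$ contains the harmonics of a generating irreducible set.
\end{remark}

\section{The main cluster}

For every force (\ref{eq}) and every $\nu\in[0,1]$, the solution started at a time $s$ converges modulo constants as $s\to-\infty$. The limit does not depend on the initial potential. It is the \emph{stationary solution} \cite{IK,GIKP}; we recall the short proof in Section~\ref{s:semi}. Its trajectories form the \emph{stationary flow}. Irreducibility is not assumed in this section.

\begin{theorem}\label{t:main}
Let $\modes$ be generating, let $0\le\nu\le\nu_0$, and let $X_{s,t}$ be the stationary flow.

{\bf Existence:} There is a trajectory $z:\R\to M$ such that $z(t)$ is $\F_t$-measurable for every $t$. The point $z(t)$ is a fixed function of the increments $G(\cdot,t+u)-G(\cdot,t)$, $u\le0$.

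{\bf Attraction:} For all $s<t$ and every $\F_s$-measurable point $a$,
$$
\PP\{\dist(X_{s,t}(a),z(t))>e^{-c(t-s)/\nu}\}\le Ce^{-c(t-s)}.
$$
In particular, if $\nu=0$ and a unit mass is released at time $s$, the expected mass outside the point $z(t)$ is at most $Ce^{-c(t-s)}$.

{\bf Uniqueness:} Any trajectory $z':\R\to M$ such that $z'(t)$ is $\F_t$-measurable for every $t$ coincides with $z$ almost surely.
\end{theorem}

For $\nu=0$ we call $z$ the \emph{main cluster}. The assumption of the theorem is necessary, and the theorem itself shows what happens without it. Let
$$
\Gamma=\{h\in M: k\cdot h\in2\pi\Z\ \text{ for all }k\in\modes\}
$$
be the group of translations which preserve the force.

\begin{corollary}
Let $\modes$ be arbitrary and $\nu=0$. The stationary flow brings any given particle to one random coset of $\Gamma$, in a finite time with an exponential tail. If the matter is initially uniform, the expected total variation distance from its distribution at time $t$ to the uniform distribution on this coset is at most $Ce^{-ct}$. Thus in the limit:
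\begin{itemize}
\item if $\modes$ is generating, there is one cluster;
\item if $\modes$ generates a subgroup of finite index $n$, there are $n$ clusters of equal mass;
\item if $\modes$ has rank $d-j<d$, there are no clusters, and the matter fills finitely many parallel flat $j$-dimensional tori.
\end{itemize}
\end{corollary}

\begin{proof}
The quotient $M/\Gamma$ is a flat torus whose dual lattice is generated by $\modes$. The stationary solution is the limit of solutions with zero initial potential, so it is lifted from $M/\Gamma$. Hence the stationary flow commutes with $\Gamma$ and covers the stationary flow of $M/\Gamma$. Apply Theorem~\ref{t:main} to the latter. The image of the uniform measure is $\Gamma$-invariant, so its restriction to the coset is uniform.
\end{proof}

The flow map is onto, so some particles are never absorbed. On the circle only the global minimizer escapes. In general, define the \emph{basin} of the main cluster by
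$$
\mathcal B=\{a\in M: X_t(a)=z(t)\ \text{ for some }t\ge0\}.
$$

\begin{theorem}\label{t:basin}
Let $\modes$ be generating and $\nu=0$. For the stationary flow the following holds almost surely.

{\bf Topology:} The basin $\mathcal B$ is open and homeomorphic to $\R^d$.

{\bf Dimension:} The set $M\setminus\mathcal B$ has Hausdorff dimension at least $d-1$ and upper box dimension at most $d-c$.
\end{theorem}

Finally, the main cluster does not depend on the initial velocity or on the regularization. Allow the matter a diffusivity $\kappa\ge0$, with $\kappa=0$ if $\nu=0$. This means that
\begin{equation}\label{sde}
dx=\nabla\pot(x,t)\,dt+\sqrt{2\kappa}\,d\beta ,
\end{equation}
where $\beta$ is a Brownian motion independent of the force. Equivalently, the density obeys the equation $\varrho_t+\dv(\varrho\nabla\pot)=\kappa\Delta\varrho$.

\begin{theorem}\label{t:lim}
Let $\modes$ be generating and let $z$ be the main cluster.

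{\bf Universality:} We have
$$
\EE\dist(x(t),z(t))\to0\quad\text{as }(t,\nu,\kappa)\to(\infty,0,0),
$$
uniformly in the initial potential and the initial point. The values $\nu=\kappa=0$ are allowed.

{\bf Inviscid limit for all times:} Let $X^\nu_t$ be the flow with viscosity $\nu$ and a fixed initial potential. Then
$$
\sup_{t\ge0}\ \sup_{a\in M}\ \EE\dist(X^\nu_t(a),X^0_t(a))\to0\quad\text{as }\nu\to0.
$$
\end{theorem}

\begin{remark}
Two questions remain open. If $\modes$ is generating but reducible and the initial velocity is arbitrary, we prove the convergence of Theorem~\ref{t:lim}, but not adhesion in finite time. We also do not know whether the main cluster exists for every inhomogeneous force $\sum F_jW_j$ for which $(F_j)$ is an embedding of the torus, as assumed in \cite{IK}.
\end{remark}

\section{Semiconcave potentials}\label{s:semi}

The estimates of this section are essentially known, and we prove them in the form we need. Let $\|\cdot\|_m$ be the $C^m$ norm on $M$, and let $\osc f=\max f-\min f$. Denote by $K(f)$ the least $K\ge0$ such that $f-K|x|^2/2$ is concave on $\R^d$. By periodicity,
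\begin{equation}\label{per}
\osc f+\sup|\nabla f|+\int_M|\Delta f|\le CK(f).
\end{equation}

For the moment let $G$ be any right-continuous, piecewise continuous function of $t$ with values in $C^\infty(M)$. A jump of $G$ is a \emph{kick}: it is simply added to $\pot$. For $\nu>0$ the function $e^{-(\pot-G)/2\nu}$ satisfies a linear parabolic equation. So the solution exists for any continuous initial potential and is smooth in $x$ at later times. Solutions with the same $\nu$ and $G$ have two further properties.

{\bf Comparison:} $\|\pot-\tilde\pot\|_0$ and $\osc(\pot-\tilde\pot)$ do not increase with time.

{\bf Superposition:} If $\pot_0,\dots,\pot_d$ are solutions, then so is $-2\nu\log\sum_i e^{-\pot_i/2\nu}$.

In the next three lemmas the viscosities belong to $(0,1]$. The first lemma is Kruzhkov's maximum principle; see \cite{Bor} for its use with white forces.

\begin{lemma}\label{l:K}
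If $\|G(u)-G(s)\|_4\le N$ for $s\le u\le t$, then
$$
K(\pot(t))\le C\Bigl(\min\bigl\{(t-s)^{-1},K(\pot(s))\bigr\}+N+\sqrt N\Bigr).
$$
\end{lemma}

\begin{proof}
We may assume that $G(s)=0$ and that $\pot(s)$ is smooth. Put $v=\pot-G$ and $q(u)=K(v(u))$. For a unit vector $e$,
$$
(v_{ee})_t+|\nabla\pot_e|^2+\nabla\pot\cdot\nabla\pot_{ee}=\nu\Delta\pot_{ee}.
$$
Where $v_{ee}$ attains its maximum $q$ over $x$ and $e$, we have $\nabla v_{ee}=0$ and $\Delta v_{ee}\le0$. Moreover $|\nabla\pot_e|^2\ge q^2/2-CN^2$ there, and $|\nabla\pot|\le C(q+N)$ by (\ref{per}). So the upper derivative of $q$ is at most $-q^2/4+A^2$, where $A^2=C(N^2+N)$. Hence $q(t)\le2A+\min\{4/(t-s),q(s)\}$.
\end{proof}

The second lemma is the key inequality of \cite{B}.

\begin{lemma}\label{l:traj}
Let $x$ and $\tilde x$ be trajectories of potentials $\pot$ and $\tilde\pot$, lifted to $\R^d$. Suppose that $K(\pot(u))\le K(u)$ and $K(\tilde\pot(u))\le K(u)$. Then
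$$
|x(t)-\tilde x(t)|^2\le e^{2\int_s^tK}\Bigl(|x(s)-\tilde x(s)|^2+2\int_s^t\osc(\pot-\tilde\pot)\,du\Bigr).
$$
In particular, $X_{s,t}$ is Lipschitz with the constant $\exp\int_s^tK(\pot(u))\,du$. If $x$ solves (\ref{sde}) instead, the inequality holds for the mean over $\beta$, with $2d\kappa(t-s)$ added in the brackets.
\end{lemma}

\begin{proof}
Add the semiconcavity inequalities for $\pot$ at $x$ and for $\tilde\pot$ at $\tilde x$. This gives
$$
(\nabla\pot(x)-\nabla\tilde\pot(\tilde x))\cdot(x-\tilde x)\le\osc(\pot-\tilde\pot)+K|x-\tilde x|^2 .
$$
Now apply Gronwall's lemma, together with It\^o's formula in the last case.
\end{proof}

The third lemma uses the $L^1$ method, as in \cite{LT}.

\begin{lemma}\label{l:stab}
Let $\pot$, $\tilde\pot$ be solutions on $[0,T]$ with viscosities $\nu$, $\tilde\nu$ and forces $G$, $\tilde G$, where $G(0)=\tilde G(0)=0$. Suppose that $\|G(t)\|_4$, $\|\tilde G(t)\|_4$, $K(\pot(0))$ and $K(\tilde\pot(0))$ are at most $A$, and that
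$$
\nu+\tilde\nu+\|\pot(0)-\tilde\pot(0)\|_0+\int_0^T\|G-\tilde G\|_1\,dt\le\delta\le1 .
$$
Then on $[0,T]$
$$
\|(\pot-G)-(\tilde\pot-\tilde G)\|_0\le C(A,T)\,\delta^{1/(d+1)} ,
$$
and trajectories with a common initial point stay within $C(A,T)\,\delta^{1/(2d+2)}$ of each other.
\end{lemma}

\begin{proof}
Put $w=(\pot-G)-(\tilde\pot-\tilde G)$ and $b=(\nabla\pot+\nabla\tilde\pot)/2$. Then
$$
w_t+b\cdot\nabla w=-b\cdot\nabla(G-\tilde G)+\nu\Delta\pot-\tilde\nu\Delta\tilde\pot .
$$
By Lemma~\ref{l:K} and (\ref{per}), the quantities $|b|$, $\dv b$, $|\nabla w|$, $\int|\Delta\pot|$ and $\int|\Delta\tilde\pot|$ are bounded above in terms of $A$. Multiplying by the sign of $w$ and integrating, we get $\int_M|w|\le C(A,T)\delta$. Since $w$ is Lipschitz, the uniform bound follows. The claim about trajectories now follows from Lemma~\ref{l:traj}.
\end{proof}

So the potentials and the trajectories converge uniformly on finite time intervals as $\nu\to0$. The comparison property and the three lemmas pass to the limit, and from now on we use them for $\nu=0$ too. The limit potential is the usual viscosity solution. It coincides with the classical solution while the latter exists, and without a force it is given by the Hopf--Lax formula.

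We return to the random force and record two consequences. First, put
$$
N_j=\sup_{j\le u\le j+2}\|G(u)-G(j)\|_4 .
$$
These variables have the same law and finite exponential moments. Those with indices of the same parity are independent. By Lemma~\ref{l:K}, $K(\pot(u))\le C(1+N_j)$ for $j+1\le u\le j+2$. The exponential Chebyshev inequality now shows that, for any solution started at time $0$,
\begin{equation}\label{ld}
\PP\Bigl\{\int_1^tK(\pot(u))\,du>Ct\Bigr\}\le Ce^{-ct},\qquad t\ge1 .
\end{equation}

Second, $G$ stays arbitrarily close to its initial value for an arbitrarily long time with positive probability. By Lemma~\ref{l:K} and (\ref{per}), every potential is nearly constant at the end of such a \emph{quiet interval}. Together with comparison this gives, for any two solutions started at or before $s$ with the same $\nu\in[0,1]$,
\begin{equation}\label{D}
\osc(\pot(t)-\tilde\pot(t))\le D(s,t):=C\inf_{[s',t']\subset[s,t]}\Bigl(\frac1{t'-s'}+N'+\sqrt{N'}\Bigr).
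\end{equation}
Here $N'=\sup_{s'\le u\le t'}\|G(u)-G(s')\|_4$. By the independence of increments, $D(s,t)\to0$ almost surely as $s\to-\infty$. This proves that the stationary solution exists and is unique. For this solution (\ref{ld}) holds with the integral over $[0,t]$.

\section{The trap}

Let $p_0,\dots,p_d$ be the vertices of a regular simplex inscribed in the unit sphere. Thus
$$
p_i\cdot p_j=-1/d\quad(i\ne j),\qquad \sum_ip_i=0,\qquad -|x|\le\min_ip_i\cdot x\le-|x|/d .
$$
Denote by $B_R$ the ball of radius $R$ around the origin of $M$. Fix $r>0$ so small that there are smooth functions $h_i$ on $M$ with
$$
|\nabla h_i|\le2\ \text{ on }M,\qquad h_i(x)=p_i\cdot x\ \text{ on }B_{140d^2r}.
$$
Put $H=\min_ih_i$ and $\tau=62d^2r$.

\begin{lemma}\label{l:trap}
There is $\delta_0>0$ with the following property. Let
$$
0<\nu\le\delta_0,\qquad\osc(\pot(0)-H)\le\delta_0,\qquad\|G(t)-G(0)\|_4\le\delta_0\quad(0\le t\le\tau).
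$$
If two particles are in $B_{5r}$ at time $r$, then their distance at time $\tau$ is at most $e^{-c/\nu}$ times their distance at time $\tau-r$.
\end{lemma}

Nothing is assumed here about the derivatives of $\pot(0)-H$.

\begin{proof}
We may assume that $G(0)=0$ and $\|\pot(0)-H\|_0\le\delta_0$. Put $\eps=2\nu$. By $o(1)$ we denote quantities which tend to zero uniformly as $\delta_0\to0$.

\emph{Branches.} Let $\pot_i$ be the solution with the initial potential
$$
\pot_i(0)=h_i+\pot(0)+\eps\log\sum_je^{-h_j/\eps}=h_i+o(1).
$$
Then $e^{-\pot/\eps}=\sum_ie^{-\pot_i/\eps}$ at time $0$, and by superposition at all times.

By the Hopf--Lax formula, the unforced inviscid solution starting from $h_i$ equals $p_i\cdot x-t/2$ on $B_{8dr}\times[0,\tau]$. Indeed, the minimizing point is within $2\tau$ of $x$, where $h_i$ is still linear. So comparison and Lemma~\ref{l:stab} give
\begin{equation}\label{br0}
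\pot_i=p_i\cdot x-t/2+o(1)\quad\text{on }B_{8dr}\times[0,\tau].
\end{equation}
By Lemma~\ref{l:K}, $K(\pot_i(t))\le C$ for $r/2\le t\le\tau$. A function with bounded $K$ which is uniformly close to a linear one has a close gradient in a smaller ball. Hence $\nabla\pot_i=p_i+o(1)$ on $B_{7dr}\times[r/2,\tau]$.

For a unit vector $e$, the function $u=\partial_e(\pot_i-G)-p_i\cdot e$ is $o(1)$ on this set, and it satisfies
$$
u_t+\nabla\pot_i\cdot\nabla u-\nu\Delta u=-\nabla\pot_i\cdot\nabla G_e+\nu\Delta G_e=O(1).
$$
In the variables $x/\nu$, $t/\nu$ this is the heat equation with a drift bounded by $2$ and a right side $O(\nu)$. For such an equation in a unit cylinder, the gradient at the top center is bounded by a constant times the sum of the suprema of the solution and of the right side \cite{LSU}. Hence $\nu|\nabla u|=o(1)$. We have proved that
\begin{equation}\label{br1}
\nabla\pot_i=p_i+o(1),\qquad\nu D^2\pot_i=o(1)\quad\text{on }B_{6dr}\times[r,\tau].
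\end{equation}

\emph{Capture.} The weights $\lambda_i=e^{(\pot-\pot_i)/\eps}$ have the sum $1$, and
\begin{equation}\label{hess}
\nabla\pot=\sum_i\lambda_i\nabla\pot_i,\qquad
D^2\pot=\sum_i\lambda_iD^2\pot_i-\frac1\eps\sum_i\lambda_i(\nabla\pot_i-\nabla\pot)\otimes(\nabla\pot_i-\nabla\pot).
\end{equation}
Put $m=\sum\lambda_ip_i$. On the set in (\ref{br1}) we get $\nabla\pot=m+o(1)$ and $\nu\Delta\pot=-(1-|m|^2)/2+o(1)$. Consider the function
$$
V=\sum_i(\pot_i-\pot)=-\eps\sum_i\log\lambda_i .
$$
The force cancels in $\pot_i-\pot$, and along a trajectory of $\pot$
$$
\frac d{dt}(\pot_i-\pot)=-\tfrac12|\nabla\pot_i-\nabla\pot|^2+\nu\Delta\pot_i-\nu\Delta\pot .
$$
Since $\sum_i|p_i-m|^2=(d+1)(1+|m|^2)$, summation gives
$$
\frac{dV}{dt}=-(d+1)|m|^2+o(1)=-\frac{(d+1)^2}d\sum_i\Bigl(\lambda_i-\frac1{d+1}\Bigr)^2+o(1).
$$
Let $C_1=(d+1)\log(2d+2)$. If $V\ge C_1\eps$, then $\lambda_i\le1/(2d+2)$ for some $i$. For small $\delta_0$ we conclude that, inside $B_{6dr}$,
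\begin{equation}\label{lyap}
\frac{dV}{dt}\le-\frac1{5d}\quad\text{whenever }V\ge C_1\eps .
\end{equation}

By (\ref{br0}), $V=-(d+1)\min_ip_i\cdot x+o(1)$. Therefore
$$
\frac{d+1}d|x|-o(1)\le V\le(d+1)|x|+o(1).
$$
At time $r$ both particles have $V\le5(d+1)r+o(1)$. By (\ref{lyap}) this bound persists, so they stay in the ball $|x|\le5dr+o(1)$. Again by (\ref{lyap}), they reach the set $V\le C_1\eps$ within the time $60d^2r$ and never leave it. So both are in this set during $[\tau-r,\tau]$.

\emph{Contraction.} During this interval $0\le\pot_i-\pot\le C_1\eps$ at both particles $x$ and $y$. By (\ref{br1}), the difference of the values of $\pot_i-\pot_0$ at $x$ and $y$ is
$$
(p_i-p_0)\cdot(x-y)+o(1)|x-y| .
$$
The vectors $p_i-p_0$, $i\ge1$, form a basis, so $|x-y|\le C\eps$. Hence $\pot_i-\pot\le C\eps$ on the segment $[x,y]$, that is, all $\lambda_i\ge c$ there. For every unit vector $e$,
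$$
\sum_i((p_i-m)\cdot e)^2\ge\sum_i(p_i\cdot e)^2=\frac{d+1}d .
$$
So (\ref{hess}) gives $\pot_{ee}\le C-c/\eps$ on the segment. For small $\delta_0$ it follows that $\frac d{dt}|x-y|\le-(c/\nu)|x-y|$, and we integrate this over the time $r$.
\end{proof}

\section{Steering particles into the trap}

In this section $\nu=0$, the force is a control, and all solutions are smooth. Let $\mathcal E$ be the linear span of the functions $\cos k\cdot x$ and $\sin k\cdot x$, $k\in\modes$.

\begin{defin}
A \emph{state} is a triple $(S,x,y)$, where $S\in C^\infty(M)$ is a potential taken modulo constants and $x,y\in M$ are two particles. A \emph{smooth control} is a finite succession of operations of two kinds:
\begin{itemize}
\item a kick $S\mapsto S+f$ with $f\in\mathcal E$;
\item the unforced evolution of $S$, $x$, $y$ over an interval on which the solution remains smooth.
\end{itemize}
A state is \emph{accessible} from a given one if it lies in the closure of the set of results of smooth controls. We use the $C^\infty$ topology for $S$.
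\end{defin}

By the method of characteristics, a smooth control remains applicable to all nearby states, and its result depends continuously on the state. So accessibility is transitive.

\begin{lemma}\label{l:steer}
Let $\modes$ be generating and irreducible. For any $h\in C^\infty(M)$ and $a,b\in M$, some state $(h,x,y)$ with $x,y\in B_r$ is accessible from $(0,a,b)$.
\end{lemma}

\begin{proof}
Let $\mathcal A$ be the set of $f\in C^\infty(M)$ such that $(S+f,x,y)$ is accessible from every state $(S,x,y)$. It is a closed additive semigroup. Hence $\mathcal L=\{f:\R f\subset\mathcal A\}$ is a closed linear space. It contains $\mathcal E$ and the constants. We first show that $\mathcal L=C^\infty(M)$. This part follows the saturation argument of \cite{DN}.

\emph{New kicks.} Let $f\in\mathcal L$. Add $\lambda f$ to $S$, let the state evolve for the time $2/\lambda^2$, and subtract $\lambda f$. The resulting potential is $\lambda\psi(\cdot,2/\lambda)-\lambda f$, where $\psi$ is the unforced solution starting from $f+S/\lambda$. For large $\lambda$ this solution is smooth, and in every $C^m$ norm
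$$
\psi(\cdot,2/\lambda)=f+S/\lambda-|\nabla f|^2/\lambda+O(\lambda^{-2}).
$$
The particles move by $O(1/\lambda)$. Letting $\lambda\to\infty$, we get $-|\nabla f|^2\in\mathcal A$.

\emph{New harmonics.} Call $k\in\Lambda^*$ \emph{good} if $\cos(k\cdot x+\alpha)\in\mathcal L$ for all $\alpha$. Zero and the vectors of $\modes$ are good, and $-k$ is good together with $k$. For good $k$ and $l$ and real $A$ put
$$
f=A\cos(k\cdot x+\alpha)+\cos l\cdot x,\qquad g=-A\sin(k\cdot x+\alpha)+\sin l\cdot x .
$$
Then $\mathcal A$ contains the function
$$
-|\nabla f|^2-|\nabla g|^2=\mathrm{const}+2A\,(k\cdot l)\cos((k+l)\cdot x+\alpha).
$$
So the sum of two non-orthogonal good vectors is good. In particular, all integer multiples of a good vector are good.

Let $L$ be a subgroup of $\Lambda^*$ consisting of good vectors. Let $k$ be a good vector with $k\cdot k'\ne0$ for some $k'\in L$. Take $l\in L$ and an integer $n\ne0$. For a large integer $N$ the vector $l+Nk'$ is not orthogonal to $nk$, so $l+Nk'+nk$ is good. This vector is not orthogonal to $-Nk'$, so $l+nk$ is good. Thus $L+\Z k$ consists of good vectors.

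Start with the subgroup generated by one vector of $\modes$. As long as $\modes\not\subset L$, irreducibility provides a vector $k\in\modes\setminus L$ which is not orthogonal to $L$, and we enlarge $L$. An increasing chain of subgroups of $\Lambda^*$ is finite, and $\modes$ is generating, so we arrive at $L=\Lambda^*$. Since $\mathcal L$ is closed, $\mathcal L=C^\infty(M)$.

\emph{Moving the particles.} Let $f$ be smooth, with $|D^2f|<1$ in the operator norm. Add $f$ to the zero potential, let the state evolve for a unit time, and subtract the resulting smooth potential. This shows that
$$
(0,\ x+\nabla f(x),\ y+\nabla f(y))
$$
is accessible from $(0,x,y)$. If $x\ne y$, take $f$ supported in a small ball around $x$. Then $x$ makes a small step in any chosen direction, while $y$ stays in place. The torus without a point is connected, so finitely many steps bring $x$ into $B_r$. Then we do the same for $y$. If $x=y$, we move the two together. At the end we add $h$.
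\end{proof}

\section{Proof of Theorem~\ref{t:pair}}

\begin{lemma}\label{l:block}
Let $\modes$ be generating and irreducible. There are positive numbers $T_1<T_2-r$, $p$ and $\rho$ with the following property. For any $\nu\in[0,\nu_0]$, any initial potential and any $a,b\in M$, there is an event of probability at least $p$ on which the following holds:
\begin{quote}
if two particles are within $\rho$ of the set $\{X_{T_1}(a),X_{T_1}(b)\}$ at time $T_1$, then their distance at time $T_2$ is at most $e^{-c/\nu}$ times their distance at time $T_2-r$.
\end{quote}
The event is determined by the force on $[0,T_2]$ and depends measurably on the data.
\end{lemma}

\begin{proof}
\emph{Choice of controls.} Mollify $H$ to get a smooth function $h$ with $|\nabla h|\le2$ and $\osc(h-H)<\delta_0/4$. By Lemma~\ref{l:steer}, for each pair of points there is a smooth control which starts from the zero potential and ends with a potential $S$ such that
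$$
\osc(S-H)<\delta_0/2,\qquad|\nabla S|<3 ,
$$
and which brings both points into $B_r$. It also brings some neighborhoods of the points into $B_r$. Since $M\times M$ is compact, we can choose $\rho>0$ and finitely many controls so that, for any pair of points, one of the controls brings both their closed $\rho$-neighborhoods into $B_r$.

The zero potential does not evolve, so we can add a waiting period at the start of each control. We do this so that all controls have the same duration $T$ and no kick at time $0$. Then we append an unforced interval of length $\tau$. Each control becomes a step function $G_*:[0,T+\tau]\to\mathcal E$ with $G_*(0)=0$. In the corresponding inviscid solution the speeds after the time $T$ are at most $3$. So at time $T+r$ the two neighborhoods lie in $B_{4r}$.

\emph{Imitation by the random force.} For $0<\delta<1$ let $\Omega(G_*,\delta)$ be the event
$$
\sup_{[0,T+\tau]}\|G\|_4\le\sup\|G_*\|_4+1,\qquad
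\int_0^{T+\tau}\|G-G_*\|_1\,dt\le\delta,\qquad
\sup_{[T,T+\tau]}\|G-G_*\|_4\le\delta .
$$
It has positive probability. Indeed, replace each jump of $G_*$ by a linear interpolation on a short interval before the jump. We get a continuous path in $\mathcal E$, and $G$ follows it uniformly in $C^4$, with any given accuracy, with positive probability.

Suppose that $\Omega(G_*,\delta)$ occurs, $K(\pot(0))\le\delta$ and $0<\nu\le\delta$. After subtracting a constant we have $\|\pot(0)\|_0\le C\delta$. We compare $\pot$ with the controlled solution by Lemma~\ref{l:stab}. There are only finitely many controls, so we can fix a small $\delta$ for which
$$
\osc(\pot(T)-H)\le\delta_0,\qquad\sup_{[T,T+\tau]}\|G-G(T)\|_4\le\delta_0,\qquad\delta\le\delta_0 ,
$$
and the two neighborhoods lie in $B_{5r}$ at time $T+r$. Now Lemma~\ref{l:trap} gives the contraction by $e^{-c/\nu}$ during the last $r$ units of time. The event does not depend on $\nu$. Letting $\nu\to0$, we see that in the inviscid flow the two neighborhoods collapse into one point.

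\emph{Arbitrary potentials.} By Lemma~\ref{l:K} there are $T_1$ and an event of positive probability, a quiet interval, on which $K(\pot(T_1))\le\delta$ for all solutions and all $\nu\le\delta$. Choose the first control $G_*$ in our finite list which suits the pair $X_{T_1}(a)$, $X_{T_1}(b)$. Require that the increments of the force after $T_1$ belong to $\Omega(G_*,\delta)$. These increments are independent of $\F_{T_1}$, so the whole event has probability at least some $p>0$. It remains to put $T_2=T_1+T+\tau$ and $\nu_0=\delta$.
\end{proof}

Now we prove Theorem~\ref{t:pair}. Divide the half-line $[1,\infty)$ into blocks of length $T_2$. In each block apply Lemma~\ref{l:block} to the current potential and the current positions of the two particles. Call the block \emph{successful} if the event of the lemma occurs. Given the past, each block is successful with probability at least $p$. So, except on an event of probability $Ce^{-ct}$, at least $c_1t$ successful blocks end before the time $t$, where $c_1=p/2T_2$.

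At the end of each successful block the distance between the particles is multiplied by at most $e^{-c/\nu}$. At all other times its growth is bounded by Lemma~\ref{l:traj}. Using (\ref{ld}), we get
$$
\dist(X_t(a),X_t(b))\le\operatorname{diam}M\cdot\exp(Ct-cc_1t/\nu)
$$
outside an event of probability $Ce^{-ct}$. After decreasing $\nu_0$ and $c$, the right side is at most $e^{-ct/\nu}$ for $t\ge1$. For $t<1$ it suffices to increase $C$. For $\nu=0$ one successful block already makes the particles coincide forever. \qed

\section{Proof of Theorems \ref{t:main}--\ref{t:lim}}

Split the generating set $\modes$ into the connected components $\modes_j$ of the relation $k\cdot l\ne0$. They are irreducible and mutually orthogonal, so $\Lambda^*$ is the orthogonal direct sum of the lattices they generate. Hence $M$ is a Riemannian product of tori $M_j$, and $G$ is a sum of forces on the factors. The force on $M_j$ has the generating irreducible set $\modes_j$.

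The stationary solution is the limit of solutions with zero initial potential. So it is the sum of the stationary solutions of the factors, and the stationary flow is the product of their flows.

\subsection*{Existence, attraction and uniqueness}

Apply Theorem~\ref{t:pair} to each factor, conditionally on $\F_s$. For any $\F_s$-measurable points $a$ and $b$ we get
\begin{equation}\label{two}
\PP\{\dist(X_{s,t}(a),X_{s,t}(b))>e^{-c(t-s)/\nu}\}\le Ce^{-c(t-s)} .
\end{equation}

Fix $a_0\in M$. Use (\ref{two}) with $s=-n$, $a=a_0$ and $b=X_{-n-1,-n}(a_0)$. By the Borel--Cantelli lemma, almost surely the sequence $X_{-n,t}(a_0)$ converges as $n\to\infty$ for every integer $t$. Since the flow maps are continuous, it converges for all real $t$, and the limit $z(t)$ is a trajectory. Clearly $z(t)$ is $\F_t$-measurable.

The attraction property is (\ref{two}) with $b=z(s)$. The statement about the mass follows by Fubini's theorem. Attraction also gives $z(t)=\lim_nX_{t-n,t}(a_0)$ almost surely, so $z(t)$ is a fixed function of the past increments. For uniqueness, take $a=z'(s)$ and let $s\to-\infty$. Theorem~\ref{t:main} is proved. \qed

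\subsection*{The basin}

The basin is the product of the basins of the factors. So for the topology and for the upper bound on the dimension we may assume that $\modes$ is irreducible. We also take $\rho$ in Lemma~\ref{l:block} smaller than the injectivity radius of $M$.

The compact sets $Q_t=X_t^{-1}(z(t))$ increase with $t$, and their union is $\mathcal B$. Apply Lemma~\ref{l:block} in consecutive blocks to the pair $(z,z)$. Almost surely infinitely many blocks are successful. So there are times $t_1<t_1'<t_2<t_2'<\dots$ tending to infinity such that $X_{t_n,t_n'}$ sends the $\rho$-ball around $z(t_n)$ to the point $z(t_n')$.

By Lemma~\ref{l:stab} there is a diffeomorphism $Y_n$ of $M$ within $\rho/3$ of $X_{t_n}$: take the flow with a small viscosity and a mollified initial potential. Let $U_n$ be the preimage under $Y_n$ of the open ball of radius $\rho/2$ around $z(t_n)$. Then
$$
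Q_{t_n}\subset U_n\subset Q_{t_n'}\subset Q_{t_{n+1}} .
$$
Thus $\mathcal B$ is the union of an increasing sequence of open sets homeomorphic to $\R^d$. By Brown's theorem \cite{Br}, such a union is itself homeomorphic to $\R^d$.

In particular, $\mathcal B$ contains no non-contractible loop of $M$. So $M\setminus\mathcal B$ meets every closed geodesic parallel to a fixed vector of $\Lambda$. Its projection along these geodesics covers a $(d-1)$-dimensional torus, and therefore its Hausdorff dimension is at least $d-1$.

For the upper bound fix $a\in M$, and apply Lemma~\ref{l:block} in consecutive blocks to the trajectories of $a$ and $z(0)$. Except on an event of probability $Ce^{-ct}$, some successful block ends before $t$, and all maps $X_u$, $u\le t$, are Lipschitz with the constant $e^{Ct}$. Then the ball of radius $\rho e^{-Ct}$ around $a$ lies in $\mathcal B$. Hence
$$
\PP\{\dist(a,M\setminus\mathcal B)<\eta\}\le C\eta^{c},\qquad0<\eta<1 .
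$$
So the $\eta$-neighborhood of $M\setminus\mathcal B$ has expected volume at most $C\eta^c$. By the Borel--Cantelli lemma, this volume is almost surely at most $\eta^{c/2}$ for $\eta=2^{-n}$ and all large $n$. The upper box dimension is therefore at most $d-c/2$. Theorem~\ref{t:basin} is proved. \qed

\subsection*{The joint limit}

Let $\pot$ be a solution with viscosity $\nu\le1$ started at time $0$, and let $x$ be its particle. Let $\pot_\infty$ be the inviscid stationary solution, with the flow $X_{s,t}$. Fix $T,T'\ge1$. For $t\ge T+T'$ put $s=t-T$ and $s'=s-T'$. Denote by $\psi^\nu$ the solution with viscosity $\nu$ which starts from zero at time $s'$. By (\ref{D}), on $[s,t]$ we have
$$
\osc(\pot-\pot_\infty)\le2D(s',s)+2R_\nu,\qquad R_\nu=\sup_{[s',t]}\|\psi^\nu-\psi^0\|_0 .
$$
By Lemma~\ref{l:K}, $K(\pot)$ and $K(\pot_\infty)$ are bounded on $[s,t]$ by a variable $K_T$ which depends only on the force on $[s-1,t]$. By Lemma~\ref{l:traj}, the mean over $\beta$ of the squared distance from $x(t)$ to $X_{s,t}(x(s))$ is at most
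$$
2Te^{2TK_T}\bigl(2D(s',s)+2R_\nu+d\kappa\bigr).
$$
The law of this bound does not depend on $t$ or on the initial data. It tends to zero in probability if first $\nu,\kappa\to0$ (Lemma~\ref{l:stab}) and then $T'\to\infty$.

The point $x(s)$ depends only on $\F_s$ and $\beta$. So, by Theorem~\ref{t:main} applied conditionally on $\beta$, $X_{s,t}(x(s))=z(t)$ with probability at least $1-Ce^{-cT}$. Distances on $M$ are bounded, and therefore
$$
\limsup_{(t,\nu,\kappa)\to(\infty,0,0)}\ \sup\ \EE\dist(x(t),z(t))\le Ce^{-cT},
$$
where the supremum is over the initial potentials and the initial points. Since $T$ is arbitrary, universality follows.

Finally, let $\eta>0$. By universality there is $t_0$ such that, for $t\ge t_0$ and small $\nu$, both $X^\nu_t(a)$ and $X^0_t(a)$ are within $\eta$ of $z(t)$ in the mean. On $[0,t_0]$ the flows $X^\nu$ converge to $X^0$ uniformly, almost surely, by Lemma~\ref{l:stab}. The bounded convergence theorem completes the proof of Theorem~\ref{t:lim}. \qed

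\end{document}
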